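\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[left=1in,right=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\vv}{\mathbf v}
\newcommand{\vh}{\mathbf h}
\newcommand{\vz}{\mathbf z}
\newcommand{\ve}{\mathbf e}
\newcommand{\vd}{\mathbf d}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}
\newcommand{\Q}{\mathcal Q}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\HH}{\mathcal H}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
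\newcommand{\bp}{\bar\varphi}
\newcommand{\vs}{\varsigma}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Singularities of Current-Vortex Sheets]{Finite-Time Singularities of Stable Incompressible Current-Vortex Sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every planar incompressible current-vortex sheet satisfying the strict Syrovatskij condition has arbitrarily small smooth perturbations whose curvature blows up in finite time. Up to the singular time the interface is a graph of small slope, the Syrovatskij condition holds uniformly, and the vorticity and the current belong to $L^1_tL^\infty_x$. The solutions are independent of one tangential direction, and the singularity is an asymptotically self-similar breaking surface wave.
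\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Formulations of the problems}
Two ideal incompressible plasmas of constant densities $\rho_\pm>0$ fill the two sides $\Omega_t^\pm$ of a moving hypersurface $\Gamma_t\subset\R^d$, $d=2,3$. In $\Omega^\pm_t$, their velocities $\vv_\pm$, magnetic fields $\vh_\pm$ and total pressures $p^\pm$ obey
\[
(\mathrm{MHD})\quad
\begin{cases}
\pd_t\vv+(\vv\cdot\nabla)\vv+\rho^{-1}\nabla p=(\vh\cdot\nabla)\vh,\\
\pd_t\vh+(\vv\cdot\nabla)\vh=(\vh\cdot\nabla)\vv,\\
\Div\vv=\Div\vh=0.
\end{cases}
\]
There is no surface tension. If $\mathbf N$ is the unit normal and $V_\Gamma$ the normal speed of $\Gamma_t$, then
\[
(\mathrm{BC})\qquad \vv_\pm\cdot\mathbf N=V_\Gamma,\qquad \vh_\pm\cdot\mathbf N=0,\qquad p^+=p^-\qquad\text{on }\Gamma_t .
\]
A \emph{planar sheet} is a steady solution made of a hyperplane and constant vectors $\vv^0_\pm,\vh^0_\pm$ tangent to it. For $d=3$ the strict Syrovatskij condition is
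\begin{equation}\label{Syr}
(\rho_++\rho_-)|\vh_+\times\vh_-|^2>\rho_+|\vh_+\times(\vv_+-\vv_-)|^2+\rho_-|\vh_-\times(\vv_+-\vv_-)|^2\quad\text{on }\Gamma_t.
\end{equation}
Under \eqref{Syr} the problem is locally well-posed. This paper asks whether a smooth sheet can become singular while \eqref{Syr} continues to hold.

\subsection{Physical background}
A tangential discontinuity such as the magnetopause is Kelvin--Helmholtz unstable unless magnetic tension outweighs the shear. When it does, disturbances travel along the sheet as surface waves. The problem has no length scale, so these waves do not disperse, and one expects them to steepen. The mechanism differs from that of acoustic shocks: the plasmas are incompressible, and the wave acts on itself nonlocally through the pressure.

\subsection{Previous works}
The stability condition goes back to Syrovatskij \cite{Sy}. Coulombel--Morando--Secchi--Trebeschi \cite{CMST} obtained nonlinear a priori estimates under a stronger condition, and Sun--Wang--Zhang \cite{SWZ} proved local well-posedness under \eqref{Syr}. Liu--Xin \cite{LX} removed the assumption that the interface is a graph. They pointed to the long-time dynamics, and to the formation of singularities, as the next problem. Cai--Lei \cite{CL} proved global stability in a two-dimensional strip when both plasmas carry the same background field; see \cite{Cai} for a plasma-vacuum analogue.

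For other backgrounds, Al\`i--Hunter \cite{AH} derived a nonlocal amplitude equation for weakly nonlinear surface waves. It is the model of Hamilton--Il'insky--Zabolotskaya \cite{HIZ} for Rayleigh waves, and numerical solutions of it form singularities. Hunter \cite{Hu} proved short-time existence for this equation, and Pierre--Coulombel \cite{PC} constructed approximate current-vortex sheets to all orders.

The splash singularities of water waves \cite{CCFGG} have a counterpart for a plasma in vacuum \cite{CEH}, but are excluded for regular planar two-fluid Euler interfaces \cite{FIL,CS}; see \cite{Hao} for a conditional magnetic version. Blow-up in the interior of a three-dimensional fluid has recently been obtained for the Euler equations \cite{ABC} and for ideal MHD \cite{MHD}. Self-similar shocks are known for compressible flow \cite{BSV} and for nonlocal perturbations of the Burgers equation \cite{Ya,OP}, where the Burgers profile governs the singularity. In our problem the nonlocal term has the same scaling as the transport term, and a different profile is needed.

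We know of no earlier proof that a current-vortex sheet can become singular within the stable regime.

\section{Main Results}

``Smooth'' means $C^\infty$ up to the interface from either side, and $H$ is the Hilbert transform. The exponent $\mu\in(\frac47,1)$ and the function $\bp\not\equiv0$ are universal; they are constructed in Proposition \ref{profile}.

\subsection{Breaking of surface waves in two dimensions}
Consider the planar sheet $\{x_2=0\}$, $\vv^0_\pm=(u^0_\pm,0)$, $\vh^0_\pm=(b^0_\pm,0)$, with
\begin{equation}\label{hyp}
b^0_+b^0_-\ne0,\qquad |u^0_+-u^0_-|<|b^0_+|+|b^0_-|,\qquad (u^0_+,|b^0_+|)\neq(u^0_-,|b^0_-|).
\end{equation}
The first two conditions imply linear stability. The third excludes the state whose global stability is proved in \cite{CL}.

\begin{thm}[$d=2$]\label{thm2}
Assume \eqref{hyp}. There are $C,\nu,r_0>0$ such that for each small $\eps>0$ there is a smooth datum which equals the planar sheet for $|x|\geq r_0$ and differs from it by $O(\eps)$ in every $C^k$ norm, and whose solution is smooth on $[0,T)$, $T=(\mu\eps)^{-1}$, and has the following properties.
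\begin{enumerate}[\rm(i)]
\item $\Gamma_t$ is a graph. Its slope, $\vv_\pm-\vv^0_\pm$ and $\vh_\pm-\vh^0_\pm$ are bounded by $C\eps^{1/4}$ in $C^\gamma$ for $t<T$, where $\gamma=\frac{1-\mu}{2\mu}$.
\item Let $\kappa(t,\cdot)$ be the curvature of $\Gamma_t$ as a function of the arclength from a suitable moving point. For some constant $A\ne0$, as $t\to T$,
\[
(T-t)\,\kappa\big(t,(1-t/T)^{1/\mu}X\big)\longrightarrow A\,H\bp(X)\quad\text{uniformly in }X\in\R.
\]
In particular, $\|\kappa(t)\|_{L^\infty}$ blows up at the rate $(T-t)^{-1}$.
\item $\|\curl\vv_\pm\|_{L^\infty}+\|\curl\vh_\pm\|_{L^\infty}\le C(T-t)^{-1}(1-t/T)^{\nu/\mu}$.
\end{enumerate}
\end{thm}

A flat background is not essential.

\begin{thm}[Curved sheets]\label{thmc}
Assume \eqref{hyp}. There is $\eps_1>0$ with the following property. Take a smooth datum which equals the planar sheet outside a compact set and whose interface is a graph. Assume that its slope, $|\vv_\pm-\vv_\pm^0|$ and $|\vh_\pm-\vh^0_\pm|$ are at most $\eps_1$; the curvature, vorticity and current are unrestricted. Then the datum has a smooth modification, arbitrarily small in $C^1$ for the interface and in $C^0$ for the fields, and supported arbitrarily close to any prescribed point of the interface, whose solution blows up in an arbitrarily short time as in {\rm(ii)}.
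\end{thm}

\subsection{Singularities under the Syrovatskij condition}

\begin{thm}[$d=3$]\label{thm3}
Let a planar sheet in $\R^3$ satisfy \eqref{Syr}. There is a tangential direction such that the conclusions of Theorem \ref{thm2} hold for a family of solutions independent of that direction, with $r_0$ and $\kappa$ referring to the cross-section. These solutions satisfy \eqref{Syr} uniformly on $[0,T)$.
\end{thm}

Thus no planar sheet satisfying \eqref{Syr} is globally stable under perturbations that are small in $H^k$ and periodic in one direction, however large $k$ is. By (iii), the integral in the continuation criterion for bulk MHD \cite{CKS} stays finite. That criterion therefore fails for current-vortex sheets, even if one also assumes uniform stability and a uniformly embedded interface.

\begin{rk}
The singularity is a loss of regularity of the interface, not a splash. We do not prove that it is stable under perturbations of the data, and we do not construct three-dimensional solutions localized in all directions.
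\end{rk}

\subsection{Main ideas}
With the magnetic flux as vertical coordinate, the problem becomes a system of scalar transport equations for two surface waves and for the Alfv\'en waves in each plasma. The right-hand sides are quadratic and lose no derivatives. This rests on the wave equation for the interface found in \cite{SWZ}. The self-interaction of one surface wave is the amplitude equation of \cite{AH}.

We construct a self-similar solution of that equation among Stieltjes transforms of positive measures. Schauder's theorem was used for profiles of other nonlocal models in \cite{HQWW}. Two moment identities give $\frac47<\mu<1$, and both bounds matter. The bound $\mu>\frac12$ makes $L^2$-type norms decay in self-similar variables. The bound $\mu<1$ keeps the slope small while the curvature blows up, so that the amplitude equation remains valid down to the singularity.

All other waves cross the singular region quickly, and are controlled by Alinhac's ghost weight \cite{Al}, as in \cite{CL}. The linearization at the profile is a compact perturbation of a dissipative operator, and its finitely many unstable modes are removed by Brouwer's theorem, as in \cite{MRRS}. The same topological argument selects the planar state seen at the singular point.

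\subsection{Structure of the paper}
In \S\ref{pre} we collect the analytical tools, and in \S\ref{ref} we derive the transport system. The profile is constructed in \S\ref{sprof}. The linear estimates are in \S\ref{lin}, and the theorems are proved in \S\ref{non}. The Appendix contains the local theory.

\section{Preliminaries}\label{pre}

We write $f=\int\hat f(\xi)e^{i\xi x}d\xi$. The operator $H$ acts in $x$ with symbol $-i\sgn\xi$, and $\Pi=\frac12(1-iH)$ projects on negative frequencies. Norms of functions of $(x,y)$ are taken separately in $\{\pm y>0\}$.

\subsection{Function spaces}
Put $n=\frac{13}2$ and $\Y=L^2_yH^7_x(\{y>0\})$, and define
\[
\|f\|_\X=\|f\|_{L^4}+\|\nabla f\|_{H^6},\qquad
\|f\|_\B^2=\|f\|_{L^2}^2+\||D|^nf\|_{L^2}^2,\qquad
\|f\|_\T=\|f\|_{L^4}+\|f'\|_{H^{n-1}}.
\]
The space $\X$ consists of functions of $(x,y)$, while $\B$ and $\T$ consist of functions on $\R$.

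\begin{lem}\label{prod}
\begin{enumerate}[\rm(a)]
\item $\X\subset L^\infty$ and $\X\cdot\X\subset H^7$. The trace maps $H^7$ onto $\B$ and $\X$ into $\T$. The operator $H$ is bounded on $\X$, and harmonic extension is bounded from $\B$ to $\X$.
\item Multiplication by $a$ has norm at most $C(\|a\|_{L^\infty}+\|\nabla a\|_\X)$ on $\X$, $\Y$ and $\B$. On $\B$ its norm is also at most $C(\|a\|_{L^\infty}+\|a'\|_{H^{n-1}})$.
\item $\|\pd_x[H,a]f\|_{H^7}\le C\|a_x\|_\X\|f\|_\X$, and $\|[|D|^n,a]f'\|_{L^2(\R)}\le C\|a'\|_\T\|f\|_\B$.
\item In a half-plane, $\Delta\phi\in\X$ and $\phi_{xx}|_{y=0}\in\B$ determine $\nabla^2\phi\in\X$ uniquely and boundedly. Given $\mathbf g\in\X$, there is a unique gradient $\nabla\phi\in\X$ with $\Div(\rho\nabla\phi+\mathbf g)=0$ in $\R^2$, and it depends boundedly on $\mathbf g$. Here $\rho=\rho_\pm$ for $\pm y>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (a) and (b) follow from the Sobolev and trace inequalities. For the harmonic extension, note that it maps $L^2(\R)$ into $L^4$.

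For (c), write
\[
\pd_x[H,a]f=-a_xHf+\frac1\pi\,\mathrm{p.v.}\!\int\frac{a(x)-a(x')}{(x-x')^2}f(x')\,dx'.
\]
The integral is Calder\'on's commutator. Its $L^2$ norm is at most $C\|a_x\|_{L^p}\|f\|_{L^q}$ whenever $\frac1p+\frac1q=\frac12$ and $2\le p,q\le\infty$ \cite{Ca,Mu}. Distribute at most seven derivatives between $a_x$ and $f$. Either one factor takes all seven and the other is bounded, or both factors are in $L^4$. For the second estimate, split $a$ at frequency one. The high frequencies lie in $H^{n+1}$, where the Kato--Ponce estimate \cite{KP} applies. The low frequencies have bounded derivatives of all positive orders, so their commutator with $|D|^n$ has order $n-1$.

In (d), the $L^4$ estimate and uniqueness follow by reflection from the Calder\'on--Zygmund theorem. In the transmission problem, $\phi(x,y)-\phi(x,-y)$ solves a Dirichlet problem and $\rho_+\phi(x,y)+\rho_-\phi(x,-y)$ a Neumann problem. The $x$-derivatives are estimated in $L^2$, and the $y$-derivatives are recovered from the equation.
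\end{proof}

\subsection{Bilinear multipliers}
\begin{lem}\label{mult}
Suppose that $|\mathfrak a(\xi,\zeta)|\le\phi(\xi)$ with $\phi\in L^1\cap L^2$, and that $\mathfrak a(\xi,\zeta)\to\hat a_\pm(\xi)$ as $\zeta\to\pm\infty$ for a.e.\ $\xi$. Then
\[
Af=\iint\mathfrak a(\xi,\zeta)\hat f(\zeta)e^{i(\xi+\zeta)x}d\xi\, d\zeta
\]
differs from $a_+(1-\Pi)f+a_-\Pi f$ by a compact operator on $L^2(\R)$. In particular $\|\chi_jA\|\to0$ if $|\chi_j|\le1$ and $\chi_j\to0$ locally uniformly.
\end{lem}

\begin{proof}
After subtraction we may assume $a_\pm=0$. The part $|\zeta|\le M$ is Hilbert--Schmidt. The rest has norm at most $\int\sup_{|\zeta|>M}|\mathfrak a|\,d\xi$, which tends to zero. The last claim follows because $a_\pm$ vanish at infinity.
\end{proof}

Call a bilinear Fourier multiplier $B$ \emph{admissible} if its symbol is bounded and has limits when either frequency tends to $\pm\infty$ and the other is fixed. Let $\jp\xi^n\hat a\in L^1\cap L^2$. After composition with $\jp D^{-n}$, Lemma \ref{mult} applies to the three maps from $\B$ to $L^2$
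\begin{equation}\label{three}
f\mapsto B(a,f),\qquad f\mapsto|D|^nB(a,f),\qquad f\mapsto\big[|D|^n,\textstyle\int_0^xa\big]f'.
\end{equation}
The first is compact. The third equals $na|D|^nf$ modulo a compact operator.

\section{Reformulation of the Problem}\label{ref}

\subsection{Flux coordinates}
Let $d=2$. The sign of $\vh$ can be reversed in either plasma. After this and a Galilean transformation, \eqref{hyp} allows us to assume $|u^0_\pm|<b^0_\pm$. Let $\bar u,b$ be constants in each half-plane $\{\pm y>0\}$, close to $u^0_\pm,b^0_\pm$. All estimates will be uniform in these constants. Put $\bar a^\pm=\bar u\pm b$, so that $\bar a^-<0<\bar a^+$. On $a$, $\vz$ and $\omega$, a superscript $\pm$ labels the Els\"asser variable and a subscript labels the plasma.

For continuous functions $\chi,\eta$ of $(t,x,y)$ with $\eta_t=\chi_x$, set
\[
U=(P,S)=(\nabla\chi,\nabla\eta),\qquad q=\eta_x,\qquad J=1+\eta_y,\qquad a^\pm=(\bar a^\pm-\chi_y)/J.
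\]
At the point $(x_1,x_2)=(x,y+\eta)$ define
\[
\vz^\pm=\vv\pm\vh=(a^\pm,\ \chi_x+a^\pm q).
\]
The curves $y=\text{const}$ are magnetic lines, the interface is $y=0$, and $\pd_t+\vz^\pm\cdot\nabla$ becomes $D^\pm=\pd_t+a^\pm\pd_x$. We have
\begin{equation}\label{cont}
J_t+(Ja^\pm)_x=0,\qquad J(a^+-a^-)=2b.
\end{equation}
Hence the fields are solenoidal and $[D^+,D^-]=0$. Applied to the position vector, this gives $D^+\vz^-=D^-\vz^+=:\mathbf A$, which is the induction equation. The first two conditions in (BC) hold by construction. It remains to solve $\rho\mathbf A=-\nabla p$ with $p$ continuous.

Regard $L=\frac\rho2J\vz^+\!\cdot\vz^-$ as a function of $(P,S)$, and put $\ve=(1,q)$. Then
\[
L_P=\rho\,(Jv_2,\,-\ve\cdot\vv),\qquad
L_S=\tfrac\rho2\big(J(a^+z_2^-+a^-z_2^+),\ \vz^+\!\cdot\vz^--a^+\ve\cdot\vz^--a^-\ve\cdot\vz^+\big).
\]
By \eqref{cont} and $\ve_t+(a^\pm\ve)_x=\vz^\pm_x$, we get $\pd_tL_P+\pd_xL_S=\rho(JA_2,-\ve\cdot\mathbf A)$. The momentum equation says that this vector is $(-p_y,p_x)$. So (MHD)--(BC) reduces to
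\begin{equation}\label{sys}
S_t=P_x,\qquad \Div(\pd_tL_P+\pd_xL_S)=0\quad\text{in }\mathcal D'(\R^2).
\end{equation}
At $U=0$ one has $L_{PP}=\rho I$, $L_{PS}=\rho\bar uI$ and $L_{SS}=\rho\bar a^+\bar a^-I$.

A \emph{constant state} is a $U$ which is constant in each half-plane, with $P_1$ and $S_1$ continuous. Constant states solve \eqref{sys} and form a space $\R^6$. The following result is proved in the Appendix.

\begin{prop}\label{local}
There is $\eps_*>0$ with the following property. Let $\theta$ be a constant state, and let $U_0$ be a pair of gradients with $U_0-\theta\in H^\infty$ and $\|U_0\|_{L^\infty}\le\eps_*$. Then \eqref{sys} has a unique local solution with $U-\theta\in C^\infty_tH^\infty$. It depends continuously on $U_0-\theta$, $\theta$, $\bar u$ and $b$. It can be continued as long as $\|U\|_{L^\infty}\le\eps_*$ and $\|(U_t,\nabla U)\|_{L^\infty}$ stays bounded.
\end{prop}

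\subsection{Evolution of the vorticity and the current}
Let $\omega^\pm=\curl\vz^\pm$. The curl of $\rho D^\mp\vz^\pm=-\nabla p$ gives
\begin{equation}\label{alf}
(\pd_t+a^\mp\pd_x)\omega^\pm=Q^\pm(U)[\nabla U,\nabla U],
\end{equation}
where $Q^\pm(U)$ are quadratic forms whose coefficients are smooth in $U$.

\subsection{Evolution of the interface}
Let $p_1,p_2$ be the Cartesian derivatives of $p$, and put $G=(1+iq)(p_1-ip_2)$. The momentum equation gives
\[
G=p_x+i\rho\big(\eta_{tt}+(a^++a^-)\eta_{tx}+a^+a^-\eta_{xx}\big).
\]
By \eqref{sys}, $G$ is linear in $(U_t,U_x)$ with coefficients smooth in $U$. The equation $-\Delta p=\rho\operatorname{tr}(\nabla\vz^+\nabla\vz^-)$ becomes
\[
G_y-(MG)_x=\Sigma,\qquad M=\frac{iJ}{1+iq},\qquad\Sigma=i\rho J\operatorname{tr}(\nabla\vz^+\nabla\vz^-).
\]
For $y>0$ let $(G_+,M_+,\Sigma_+)=(G,M,\Sigma)$ and $(G_-,M_-,\Sigma_-)(x,y)=(\overline G,-\overline M,\Sigma)(x,-y)$. Both triples satisfy the same equation. Applying $\Pi$ and solving in $y$, we find that $g_\pm=\pd_x\Pi G_\pm$ satisfy
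\begin{equation}\label{geq}
g=\mathcal C\big[(M-i)g+\pd_x[\Pi,M]G+M_x\Pi G+\Sigma\big],
\end{equation}
where
\[
\widehat{\mathcal C\fh}(\xi,y)=-i\xi\,1_{\xi<0}\int_y^\infty e^{-|\xi|(y'-y)}\hat\fh(\xi,y')\,dy'.
\]
By the Young and Cauchy--Schwarz inequalities,
\begin{equation}\label{Cb}
\|\mathcal C\fh\|_\Y+\|\mathcal C\fh|_{y=0}\|_\B\le C\|\fh\|_\Y .
\end{equation}

On $y=0$ define the speeds $c_0,c_1$ by
\begin{equation}\label{roots}
\sum_\pm\rho_\pm(c-a^+_\pm)(c-a^-_\pm)=(\rho_++\rho_-)(c-c_0)(c-c_1).
\end{equation}
They are real, have opposite signs, and depend smoothly on the two traces of $U$. Let $\bar c_j$ be their values at $U=0$. By the last condition in \eqref{hyp}, we can label them so that
\[
\fm:=\rho_+(\bar c_0-\bar a^+_+)(\bar c_0-\bar a^-_+)=-\rho_-(\bar c_0-\bar a^+_-)(\bar c_0-\bar a^-_-)\ne0.
\]
Indeed, $\fm=0$ for the positive root forces $\bar a^+_+=\bar a^+_-$, and for the negative root it forces $\bar a^-_+=\bar a^-_-$. Thus $\bar c_0$ differs from $\bar c_1$ and from all four Alfv\'en speeds.

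Put $\mathcal F=\eta_{tt}+(c_0+c_1)\eta_{tx}+c_0c_1\eta_{xx}$ on $y=0$. Continuity of $p$ gives $i(\rho_++\rho_-)\mathcal F=G_+-G_-$, so
\begin{equation}\label{Fx}
\mathcal F_x=\frac{2}{\rho_++\rho_-}\operatorname{Im}(g_+-g_-)\big|_{y=0}.
\end{equation}
The functions $R_j=\chi_{xx}+c_{1-j}\eta_{xx}$, $j=0,1$, satisfy
\begin{equation}\label{Req}
(\pd_t+c_j\pd_x)R_j=\mathcal F_x-c_{0,x}R_0-c_{1,x}R_1+\eta_{xx}\,(\pd_t+c_j\pd_x)c_{1-j}.
\end{equation}
Our unknown is $W=(\varphi,\psi,\omega^+,\omega^-)\in\B^2\times\X^2$, where
\[
\varphi=\frac{\varkappa}{\bar c_0-\bar c_1}HR_0,\qquad\psi=R_1,\qquad\varkappa=\frac{2\fm}{(\rho_++\rho_-)(\bar c_1-\bar c_0)}.
\]
The equation for $\varphi$ is obtained by applying $H$ to \eqref{Req}. This adds a constant multiple of $[H,c_0]\pd_xR_0$ to the right-hand side.

\subsection{Recovery of the fields}
Let $\vd=(U_t,U_x,U_y;\chi_{xx}|_{y=0},\eta_{xx}|_{y=0})$. Its bulk components are measured in $\X$ and its boundary components in $\B$. Write $B(U)\vd$ for expressions which are linear in $\vd$, with smooth coefficients vanishing at $U=0$. Modulo such expressions,
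\begin{gather*}
\Delta(\chi+\bar a^\pm\eta)=\omega^\pm,\qquad (\chi_{xx}+\bar c_{1-j}\eta_{xx})|_{y=0}=R_j,\qquad S_t=P_x,\\
\Div\big(\rho P_t+2\rho\bar uP_x+\rho\bar a^+\bar a^-S_x\big)=0,
\end{gather*}
where the error in the last equation is under the divergence. Lemma \ref{prod}(d) therefore gives bounded linear maps $\G,\G'$, independent of $U$ and invariant under dilations, with
\begin{equation}\label{rec}
\vd=\G W+\G'\big(B(U)\vd\big).
\end{equation}
If $W=(\varphi,0,0,0)$, then $\G W$ consists of the derivatives of the linear surface wave
\begin{equation}\label{wave}
\eta=2\operatorname{Re}\phi(x-\bar c_0t+i|y|),\qquad\chi=-\bar c_0\eta,\qquad\varphi=-\varkappa H\eta_{xx}|_{y=0},
\end{equation}
where $\phi$ has only positive frequencies. Indeed, \eqref{wave} solves the equations above, the transmission condition being \eqref{roots}. The component $\psi$ generates the analogous wave of speed $\bar c_1$.

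\subsection{The quadratic terms}
In the right-hand sides of the equations for $W$, drop the term $(M-i)g$ of \eqref{geq}, freeze the undifferentiated $U$ at $0$, and replace $\vd$ by $\G W$. Denote the resulting quadratic forms by $\Q_\varphi,\Q_\psi,\Q_{\omega^\pm}$. By Lemma \ref{prod} and \eqref{Cb}, they are bounded from $\B^2\times\X^2$ into $\B,\B,H^7$ respectively. Boundary terms are treated here as traces of bulk terms, with $c_j$ extended by means of $U(x,\pm y)$. Define $\HH$ as the real symmetric bilinear form with
\begin{equation}\label{Hdef}
\widehat{\HH(\varphi,\varphi)}(\xi)=2\int_0^\infty\frac{\xi^2}{(\xi+l)^2}\,\hat\varphi(\xi+l)\overline{\hat\varphi(l)}\,dl\qquad(\xi>0).
\end{equation}

\begin{lem}\label{quad}
On $\{\omega^\pm=0\}$ the forms $\Q_\varphi$ and $\Q_\psi$ are admissible. If $W=(\varphi,0,0,0)$, then the linear part of $\pd_xc_0$ is $-2\varphi$, and
\[
\Q_\varphi(W,W)=2\varphi^2+\HH(\varphi,\varphi).
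\]
\end{lem}

\begin{proof}
If $\omega^\pm=0$, each component of $\G W$ is obtained from $\varphi,\psi$ by multipliers $(\alpha+\alpha'\sgn\xi)e^{-|\xi||y|}$ with constant $\alpha,\alpha'$. The commutator contributes the factor $(\xi+\zeta)(\sgn(\xi+\zeta)-\sgn\zeta)/\xi$. The trace of $\mathcal C$ contributes $|\xi+\zeta|/(|\xi+\zeta|+|\xi|+|\zeta|)$. All these factors are bounded, homogeneous and piecewise rational. This proves admissibility.

For the identities we may assume $\hat\varphi\in C_c^\infty(\R\setminus0)$ and use \eqref{wave}. The linear part of $\vz^\pm$ is $(\bar a^\pm-\bar c_0)(-\eta_y,\eta_x)$, and $\eta_y=\mp|D|\eta$ on $y=0^\pm$. Linearizing \eqref{roots} gives $c_0-\bar c_0=2\varkappa|D|\eta=-2\Phi'$, where $\Phi''=\varphi$. This is the first identity.

The linear parts of $R_1$ and $(\pd_t+\bar c_0\pd_x)c_1$ vanish. To leading order, with $\phi$ evaluated at $x+iy$,
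\[
M_\pm-i=\pm2\overline{\phi'},\qquad G_\pm=2i\fm\phi'',\qquad\Sigma_\pm=\pm8i\fm|\phi''|^2 .
\]
Hence the quadratic part of $g_\pm$ is
\begin{equation}\label{gq}
\pm4i\fm\,\mathcal C\big[\pd_x(\overline{\phi'}\phi'')+2|\phi''|^2\big].
\end{equation}
For $k>l>0$, the pair $\overline{\hat\phi(k)}\hat\phi(l)$ enters the bracket with coefficient $kl^2(3k-l)e^{i(l-k)x-(k+l)y}$. At $y=0$ the operator $\mathcal C$ multiplies this by $i(k-l)/2k$. Now use \eqref{Fx} and $\hat\varphi(k)=-i\varkappa k^2\hat\phi(k)$. We find that $\hat\varphi(k)\overline{\hat\varphi(l)}e^{i(k-l)x}$ enters $\frac{\varkappa}{\bar c_0-\bar c_1}H\mathcal F_x$ with coefficient $2(k-l)(3k-l)/k^2$.

With $R=-H\varphi$, the remaining terms of $\Q_\varphi$ are
\[
2H(\varphi R)+2[H,\Phi']R_x=2\varphi^2+2\pd_x[H,\Phi']R.
\]
In the last commutator the same pair has coefficient $-4(k-l)/k$. The two coefficients add up to $2(k-l)^2/k^2$, and no other pairs contribute to positive frequencies. This is \eqref{Hdef}.
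\end{proof}

\section{The Self-Similar Profile}\label{sprof}

By Lemma \ref{quad}, the amplitude equation is $\varphi_t-2(\int_0^x\varphi)\varphi_x=2\varphi^2+\HH(\varphi,\varphi)$.

\begin{prop}\label{profile}
There are $\mu\in(\frac47,1)$ and an even function $\bp\not\equiv0$ such that
\begin{equation}\label{peq}
\mu\bp+V\bp'=2\bp^2+\HH(\bp,\bp),\qquad V(X)=X-2\int_0^X\bp .
\end{equation}
Moreover $\hat{\bp}\ge0$ and $\|\hat{\bp}\|_{L^1}\le\frac13$, so that $V'\ge\frac13$. The derivatives of order $j\geq0$ of the harmonic extensions of $\bp$ and $H\bp$ are $O(\jp Z^{-5/9-j})$, where $Z=(X,Y)$.
\end{prop}

\begin{proof}
\emph{Step 1: reduction.} Let $dN$ be a positive measure on $(1,\infty)$ with distribution function $N$ and $\int r^{-2}dN<\infty$. Put
\[
F(X)=\int_1^\infty\frac{X^2N(r)\,dr}{r(X^2+r^2)},\qquad
\mathsf g(X)=\frac{F'(X)}X=\int\frac{dN(r)}{X^2+r^2},\qquad\bp=F''.
\]
For $\xi>0$ we have
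\[
\hat{\bp}(\xi)=\frac\xi2\int e^{-r\xi}dN(r)=\frac{\xi^2}2\int e^{-r\xi}N(r)\,dr.
\]
Insert the second formula for $\hat{\bp}(\xi+l)$ and the first for $\hat{\bp}(l)$ in \eqref{Hdef}. It follows that $\HH(\bp,\bp)$ is obtained from $F''$ on replacing $N(r)$ by $N(r)\int(r+r')^{-2}dN(r')$. Suppose that
\begin{equation}\label{st}
\mathsf g-\mathsf g^2=\int_1^\infty\frac{N(r)K(r)}{r(X^2+r^2)}\,dr,\qquad K(r)=\beta+\int\frac{dN(r')}{(r+r')^2}.
\end{equation}
Multiplying by $X^2$ and differentiating twice then gives \eqref{peq} with $\mu=2-\beta$.

\emph{Step 2: existence.} The complete Bernstein functions on $(0,\infty)$ form a convex cone which is closed under pointwise limits and under square roots \cite[Chapters 6--7]{SSV}. Let $\mathfrak C$ be the set of those with $f(\sigma)\le\frac54\min(1,\sqrt\sigma)$. Its elements have the unique representation
\[
f(\sigma)=\int_{(0,\infty)}\frac{\sigma}{\sigma+z}\,dm(z),\qquad m\ge0,\quad m((0,\infty))=f(\infty)\le\tfrac54 .
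\]
The set $\mathfrak C$ is convex and compact for locally uniform convergence, and this convergence implies vague convergence of $m$. For $f\in\mathfrak C$ put $z=r^2-1$, $dN=\frac z2dm$, and
\[
K(r)=1-\int\Big(\frac1{r'^2}-\frac1{(r+r')^2}\Big)dN(r'),\qquad
\mathcal Af(\sigma)=\int_1^\infty\frac{4NK}{rz}\,\frac\sigma{\sigma+z}\,dr .
\]
Then $N\le\frac58z$ and $\frac38\le K\le1$. By Fubini's theorem, both $\int4N(rz)^{-1}dr$ and $\int4Nr^{-1}z^{-2}dr$ are at most $2\int z^{-1}dN=f(\infty)$. So $\mathcal Af\le\frac54\min(1,\sigma)$.

The kernel defining $K$, multiplied by $z$, vanishes as $r'\to\infty$. Hence $K(r)$ depends continuously on $f$, and $\mathcal A$ is continuous by dominated convergence. For $0<\tau\le\frac14$, the map $f\mapsto(\mathcal Af+\tau\frac{\sigma}{1+\sigma})^{1/2}$ thus sends $\mathfrak C$ continuously into itself. By the Schauder--Tychonoff theorem it has a fixed point $f\ne0$. Differentiating $f^2$ at $\sigma=1$ gives
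\[
2f(1)f'(1)\ge\int\frac{4NK}{r^5}\,dr\ge\frac38\int\frac{dN}{r^4}=\frac3{16}f'(1).
\]
So $f(1)\ge\frac3{32}$. Letting $\tau\to0$, we obtain $f\ne0$ in $\mathfrak C$ with $f^2=\mathcal Af$.

Now set $\sigma=1+X^2$. Then $f=f(\infty)-2\mathsf g$, and the equation becomes
\[
f(\infty)\,\mathsf g-\mathsf g^2=\int_1^\infty\frac{NK}{r(X^2+r^2)}\,dr.
\]
Dividing $N$ and $K$ by $f(\infty)$ gives \eqref{st} with $N\not\equiv0$ and some $\beta>0$.

\emph{Step 3: the exponent.} Let $\gamma_0=\int r^{-2}dN=\bp(0)=\|\hat{\bp}\|_{L^1}$. Let $K_0$ and $K_1$ be the means of $K$ with respect to $Nr^{-3}dr$ and $Nr^{-5}dr$. The coefficients of $X^0$ and $X^2$ in \eqref{st} give
\[
K_0=2(1-\gamma_0),\qquad K_1=4(1-2\gamma_0).
\]
Since $K$ decreases and $\beta<K<\beta+\gamma_0$, we have $K_0\le K_1<K_0+\gamma_0$. Hence $\frac27<\gamma_0\le\frac13$, and
\[
1\le2-3\gamma_0=K_0-\gamma_0<\beta<K_0<\tfrac{10}7 .
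\]

\emph{Step 4: decay.} As $X\to\infty$ we have $\mathsf g\to0$ and $F\to\infty$, while $K(r)\to\beta$ as $r\to\infty$. So \eqref{st} gives $XF'/F\to\beta<\frac{13}9$. Therefore $N(r)\le CF(r)\le Cr^{13/9}$. Finally, $\bp+iH\bp$ is the boundary value of $-\int(X+iY+ir)^{-2}dN(r)$, which has the asserted decay.
\end{proof}

\section{Linear Systems}\label{lin}

All transport fields below are Lipschitz in space, so the energy identities are justified by the usual cut-off and mollification.

\subsection{Linearized problem for the surface wave}
The linearization of \eqref{peq} is
\[
\LL f=-Vf'-\mu f+4\bp f+2\HH(\bp,f)+2\bp'\int_0^Xf .
\]
On $\B$ this is a bounded perturbation of $-V\pd_X$, so it generates a strongly continuous group. Fix a real $z_0$ in its resolvent set. Put $\|f\|_{-1}=\|(\LL-z_0)^{-1}f\|_\B$, and let $\B_{-1}$ be the corresponding completion of $\B$.

\begin{lem}\label{spec}
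\begin{enumerate}[\rm(a)]
\item There is a compact operator $\mathcal K$ on $\B$ such that $\LL-\mathcal K+\frac1{14}$ is dissipative.
\item There are $\nu_0<\nu<\nu_1$ with $0<\nu<\frac{1-\mu}{100}$, a finite-rank projection $\PP$ commuting with $\LL$, and a Euclidean norm $|\cdot|$ on its range, such that
\[
\|e^{s\LL}(1-\PP)f\|_{-1}\le Ce^{-\nu_1s}\|f\|_{-1}\quad(s\geq0),\qquad (\LL\PP f,\PP f)\ge-\nu_0|\PP f|^2 .
\]
Also $|\PP f|\le C\|f\|_{-1}$.
\item If $a(0)=0$, then $\|af'\|_{-1}+\|a\bp'\|_\B\,\|f\|_\B\le C\|a'\|_\T\|f\|_\B$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The map $f\mapsto\bp'\int_0^Xf$ is compact on $\B$, since it gains a derivative and a power of decay. The maps $f\mapsto\bp f$ and $f\mapsto\HH(\bp,f)$ are compact from $\B$ to $L^2$ by \eqref{three}. Modulo compact quadratic forms, we thus have $(\LL f,f)_{L^2}=(\frac12-\mu)\|f\|_{L^2}^2$.

Let $w=|D|^nf$. The symbol of $2\HH$ is at most $2$ in modulus and vanishes for frequencies of equal sign. By Lemma \ref{mult}, $2|D|^n\HH(\bp,f)$ has norm at most $\frac23\|w\|_{L^2}$ modulo a compact term. Using \eqref{three} for the commutator with $V$, we get, modulo compact forms,
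\[
(|D|^n\LL f,w)_{L^2}\le\int\Big(-(n-\tfrac12)V'-\mu+4\bp+\tfrac23\Big)w^2\le-\mu\|w\|_{L^2}^2 .
\]
Since $\mu-\frac12>\frac1{14}$, this proves (a).

(b) A compact perturbation does not change the essential growth bound. So that of $e^{s\LL}$ is at most $-\frac1{14}$ \cite[Proposition IV.2.12]{EN}. By \cite[Theorem V.3.1]{EN}, the spectrum in $\operatorname{Re}z>-\frac1{20}$ consists of finitely many eigenvalues of finite multiplicity, and on the complementary invariant subspace the group has growth bound at most $-\frac1{20}$. Choose $\nu$ so that no eigenvalue has real part $-\nu$, and let $\PP$ be the Riesz projection for $\operatorname{Re}z>-\nu$. The estimates pass to $\B_{-1}$ because all operators commute with the resolvent. The norm $|\cdot|$ comes from a scaled Jordan basis.

(c) The function $\mathsf a=a/V=(X/V)\int_0^1a'(\tau X)\,d\tau$ is bounded and has its derivative in $H^{n-1}$, with norms at most $C\|a'\|_\T$. So it is a multiplier on $\B$. Now $af'=V(\mathsf af)'-(a'-\mathsf aV')f$, and $V\pd_X$ is bounded from $\B$ to $\B_{-1}$. Also $a\bp'=\mathsf a\,V\bp'$ with $V\bp'\in\B$.
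\end{proof}

\subsection{Linearized system for the transversal waves}
For $\eps>0$ put
\[
\lambda(s)=\eps e^{-(1-\mu)s},\qquad\Theta=1+\lambda^{-1/2}\jp X^{-10/9}.
\]
Note that $\Theta^{-1/2}\le\lambda^{1/100}\jp X^{1/45}$.

\begin{lem}\label{ghost}
Let $w$ solve
\[
w_s+Z\cdot\nabla w+\fc\,w_X+(\mu+j)w=\fh
\]
on a half-plane or on $\R$, where $Z=X$ in the latter case. Assume that $\fc$ has one sign, that $|\fc|\ge(C_0\lambda)^{-1}$, and that $|\fc_X|\le C_0\jp X^{-5/9}+10^{-3}$. On a half-plane, let $p=4$ if $j=0$ and $p=2$ if $j\ge1$. On $\R$, let $p=2$ and $j\geq0$. If $\eps$ is small in terms of $C_0$ and $\|\Theta^{-1/2}\fh\|_{L^p}\le Ae^{-\nu s}$, then
\[
\|w(s)\|_{L^p}\le C(\|w(0)\|_{L^p}+A)e^{-\nu s}.
\]
\end{lem}

\begin{proof}
Let $\mathfrak q=-(\sgn\fc)\lambda^{1/2}\int_0^X\jp{X'}^{-10/9}dX'$ and $E=\int e^{\mathfrak q}|w|^p$. With $d'$ the dimension of the domain,
\[
E'=\int e^{\mathfrak q}\Big[\big(d'-p(\mu+j)+\fc_X+\mathfrak q_s+X\mathfrak q_X+\fc\,\mathfrak q_X\big)|w|^p+p|w|^{p-2}w\fh\Big].
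\]
In each case $d'-p(\mu+j)\le-\frac p{14}$. Furthermore,
\[
|\mathfrak q|+|\mathfrak q_s|+|X\mathfrak q_X|\le C\lambda^{1/2},\qquad
\fc\,\mathfrak q_X\le-C_0^{-1}(\Theta-1),\qquad\jp X^{-5/9}\le\lambda^{1/4}\Theta.
\]
For any $\tau>0$ we have $|w|^{p-1}|\fh|\le\tau\Theta|w|^p+C_\tau|\Theta^{-1/2}\fh|^p$. Hence $E'\le-\frac p{15}E+CA^pe^{-p\nu s}$, and the lemma follows.
\end{proof}

\section{Nonlinear Problems}\label{non}

We use three small parameters, chosen in the order $\delta_0,\delta,\eps$. Constants $C$ do not depend on them. Put
\[
\vs(s)=\delta e^{-\nu s}.
\]
We write $o(1)$ for a quantity which can be made arbitrarily small, uniformly in $s$, by taking first $\delta$ and then $\eps$ small, and $o(\vs)=o(1)\vs$. Since $\nu<\frac{1-\mu}{100}$, we have $\lambda^{1/100}=o(\vs)$.

\subsection{Initial settings}\label{init}
The data depend on $\mathsf p\in\operatorname{ran}\PP$ and on a constant state $\theta$, with
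\[
|\mathsf p|\le2\delta_0\delta,\qquad|\theta|\le2\eps^{1/4}.
\]
With $J,q,P_2$ evaluated at $U=\theta$, choose the constants of \S\ref{ref} as
\[
b=\frac{b^0J}{\sqrt{1+q^2}},\qquad\bar u=P_2+\frac{u^0J}{\sqrt{1+q^2}}.
\]
Then the solution $U\equiv\theta$ is the given planar sheet, seen after a rotation and a Galilean transformation of size $O(\eps^{1/4})$.

Approximate $\bp$ and a basis of $\operatorname{ran}\PP$ by functions whose Fourier transforms lie in $C_c^\infty(\R\setminus0)$. This gives $\varphi_{\mathsf p}$, affine in $\mathsf p$, with $\|\varphi_{\mathsf p}-\bp-\mathsf p\|_\B\le\delta^2$. The corresponding wave \eqref{wave} at $t=0$ is a Schwartz function in each half-plane. Cut it off at a radius depending on $\delta$, so as to change it by at most $\delta^2$ in $H^9$, and call the result $\eta_{\mathsf p}$. We take
\begin{equation}\label{data}
U_0=\theta+\eps\,(-\bar c_0\nabla\eta_{\mathsf p},\nabla\eta_{\mathsf p}).
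\end{equation}

\subsection{Self-similar variables}
Let $\dot x_*=c_0(t,x_*)$ with $x_*(0)=0$. With $T=(\mu\eps)^{-1}$, define
\[
T-t=Te^{-\mu s},\qquad\ell=e^{-s},\qquad r=\ell/\lambda=\mu(T-t),\qquad Z=(X,Y)=(x-x_*,y)/\ell .
\]
Then $dt=r\,ds$. From now on $W$ and $\vd$ denote $rW$ and $r\vd$, and $g$ denotes $r^2g$, as functions of $(s,Z)$. The function $U$ is not multiplied by any factor, so the components of $\nabla_ZU$ are $\lambda$ times those of $\vd$. A component $W_j$ with speed $c_j\in\{c_0,c_1,a^\mp\}$ is now governed by the operator
\[
\pd_s+\mu+Z\cdot\nabla+\fc_j\pd_X,\qquad\fc_j=\lambda^{-1}(c_j-\dot x_*).
\]
The right-hand sides keep their form, with each differentiated function of $U$ divided by $\lambda$. Put
\[
\bar W=(\bp,0,0,0),\qquad\bar\vd=\G\bar W,\qquad f=\varphi-\bp.
\]
By \eqref{wave} and Proposition \ref{profile}, $|\nabla^j\bar\vd|\le C_j\jp Z^{-5/9-j}$.

In the original variables, consider the squares $[x_*,x_*+r]\times[0,r]$ and $[x_*,x_*+r]\times[-r,0]$. Let $U_*(s)\in\R^6$ consist of the means of $P_1,S_1$ over the first square and of $P_2,S_2$ over each square. Define
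\[
\Xi(s)=\Big(\frac{\PP f}{\delta_0\vs},\ \frac{U_*}{\lambda^{1/4}}\Big),
\]
and let $|\Xi|$ be the maximum of the Euclidean norms of its two components. By \eqref{data} and \eqref{rec},
\begin{equation}\label{start}
W(0)=\bar W+(\mathsf p,0,0,0)+o(1)\delta,\qquad\vd(0)=\bar\vd+o(1),\qquad\Xi(0)=\Big(\frac{\mathsf p}{\delta_0\delta},\frac\theta{\eps^{1/4}}\Big)+o(1).
\end{equation}

\subsection{The bootstrap}
\begin{prop}\label{boot}
Suppose that on $[0,s_1]$
\begin{equation}\label{H}
\|\vd-\bar\vd\|\le1,\qquad\|W-\bar W\|\le\vs,\qquad|\Xi|\le1 .
\end{equation}
Then $\|U\|_{L^\infty}\le C\eps^{1/4}$, and the first two bounds in \eqref{H} hold with an extra factor $\frac12$. Moreover, a component of $\Xi$ whose norm equals $1$ has strictly increasing norm at that time.
\end{prop}

\begin{proof}
\emph{Step 1: the size of $U$.} In the original variables, \eqref{H} gives
\[
\|(U_t,\nabla U)\|_{L^4}\le C\lambda\ell^{-1/2}=C\lambda^{1/2}r^{-1/2}.
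\]
Take a square of side $r(t)$ in one half-plane, whose corner moves with bounded speed. By Morrey's inequality, the oscillation of $U$ on it is at most $C\lambda^{1/2}$. By H\"older's inequality, $|\dot r|=\mu$ and $dt=r\,ds$, the mean of $U$ over it has $s$-derivative at most $C\lambda^{1/2}$. This is integrable in $s$ because $\mu<1$. Using squares with a fixed corner, and then the squares defining $U_*$, we get
\begin{equation}\label{cauchy}
\|U(t')-U(t)\|_{L^\infty(dxdy)}\le C\lambda(t)^{1/2}\quad(t'\ge t),\qquad|\pd_sU_*|\le C\lambda^{1/2}.
\end{equation}
In particular $\|U\|_{L^\infty}\le C\eps^{1/4}$.

Since $|U_*|\le\lambda^{1/4}$ and $P_1,S_1$ are continuous, both traces of $U$ at $Z=0$ are $O(\lambda^{1/4})$. Morrey's inequality now gives $|U|\le C\lambda^{1/4}\jp Z^{1/2}$. As $|U|\le1$, it follows that $|U|\le C\lambda^{1/40}\jp Z^{1/20}$. Let $B$ be smooth with $B(0)=0$, and apply Lemma \ref{prod}(b) to $B(U)$ and to $B(U)\jp Z^{-1/20}$. In each of $\X,\Y,\B$ we obtain
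\begin{equation}\label{small}
\|B(U)w\|\le C\min\big\{\eps^{1/4}\|w\|,\ \lambda^{1/40}\|\jp Z^{1/20}w\|\big\}.
\end{equation}

\emph{Step 2: the errors.} The norm of $\jp Z^{1/20}\bar\vd$ is finite, because $\frac59-\frac1{20}>\frac12$. So \eqref{small} gives $\|B(U)\vd\|\le C\lambda^{1/40}+C\eps^{1/4}\|\vd-\bar\vd\|$. Combining this with \eqref{rec},
\begin{equation}\label{dlin}
\vd=\G W+o(\vs)=\bar\vd+O(\vs),\qquad B(U)\vd=o(\vs).
\end{equation}
This improves the first bound in \eqref{H}. It also shows that freezing the coefficients and replacing $\vd$ by $\G W$ in the quadratic terms costs $o(\vs)$.

It remains to estimate $(M-i)g$ in \eqref{geq}. Let $\bar g$ be the quadratic term \eqref{gq} for $W=\bar W$. The bracket there is $O(\jp Z^{-10/9})$, together with all its derivatives. Up to a constant, $\mathcal C$ is $\Pi$ followed by the Beurling transform. The weight $\jp Z^{1/10}$ is an $A_2$ weight on the plane, and uniformly on horizontal lines, so both operators are bounded on the corresponding weighted $L^2$ space \cite[Chapter V]{St}. Recovering $Y$-derivatives from the equation, we conclude that
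\begin{equation}\label{gbar}
\jp Z^{1/20}\bar g\in H^k\quad\text{for every }k.
\end{equation}
By \eqref{geq}, \eqref{Cb} and \eqref{small},
\[
\|g-\bar g\|_\Y\le C\vs+C\|(M-i)g\|_\Y,\qquad\|(M-i)g\|_\Y\le C\lambda^{1/40}+C\eps^{1/4}\|g-\bar g\|_\Y .
\]
Hence $(M-i)g=o(\vs)$. We have shown that
\begin{equation}\label{ss}
(\pd_s+\mu+Z\cdot\nabla+\fc_j\pd_X)W_j=\Q_j(W,W)+o(\vs),
\end{equation}
with errors in $\B$ for $\varphi,\psi$ and in $\X$ for $\omega^\pm$. By \eqref{dlin}, $\nabla\fc_j$ equals a fixed linear function of $\G W$ up to $o(\vs)$. Since $\bar c_0$ differs from the other speeds and $U$ is small, the coefficients $\fc_j$ of $\psi$ and $\omega^\pm$ satisfy the hypotheses of Lemma \ref{ghost}.

\emph{Step 3: the transversal waves.} Apply Lemma \ref{ghost} to $\pd^\alpha\omega^\pm$ with $j=|\alpha|\le7$. Up to $o(\vs)$, the source is
\[
\pd^\alpha\Q_{\omega^\pm}(W,W)-[\pd^\alpha,\fc]\pd_X\omega^\pm.
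\]
This is a sum of pointwise products. Substitute $\G W=\bar\vd+O(\vs)$. The products without a factor $\nabla^k\bar\vd$ are $O(\vs^2)$. The others are $O(\lambda^{1/100})$ after multiplication by $\Theta^{-1/2}$, because $\jp X^{1/45}\nabla^k\bar\vd\in L^4\cap L^\infty$. Together with \eqref{start}, this gives
\begin{equation}\label{om}
\|\omega^\pm\|_\X=o(\vs).
\end{equation}

Next apply Lemma \ref{ghost} to $\psi$ and to $|D|^n\psi$. Up to $o(\vs)$, the sources are
\[
\Q_\psi(W,W)\qquad\text{and}\qquad|D|^n\Q_\psi(W,W)-[|D|^n,\fc_1]\psi_X.
\]
They contain three kinds of terms.
\begin{itemize}
\item Terms quadratic in $W-\bar W$, and terms linear in $\omega^\pm$. These are $o(\vs)$ by Lemma \ref{prod}(c) and \eqref{om}.
\item Terms from $\Q_\psi(\bar W,\bar W)$. This function consists of products of components of $\bar\vd$ and of the trace of $\bar g$. By \eqref{gbar}, its product with $\jp X^{1/20}$ lies in every $H^k(\R)$. So these terms are $O(\lambda^{1/100})$ after multiplication by $\Theta^{-1/2}$.
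\item Terms linear in $(f,\psi)$. By Lemma \ref{quad} they have the form \eqref{three} with $a=\bp$ or $H\bp$. As $\eps\to0$, $\Theta^{-1/2}\to0$ locally uniformly in $X$ and uniformly in $s$. By Lemma \ref{mult}, these terms are $o(\vs)$ after multiplication by $\Theta^{-1/2}$.
\end{itemize}
Therefore
\begin{equation}\label{ps}
\|\psi\|_\B=o(\vs).
\end{equation}

\emph{Step 4: the breaking wave.} Let $\tilde V=X+\fc_0-V$. Then $\tilde V(0)=0$ by the choice of $x_*$. By Lemma \ref{quad}, \eqref{om} and \eqref{ps}, we have $\tilde V'=-2f+o(\vs)$ in $\T$. Subtract \eqref{peq} from \eqref{ss}, and use Lemma \ref{quad} and Lemma \ref{spec}(c). This gives
\begin{equation}\label{feq}
f_s=\LL f-\tilde Vf_X+o(\vs)\quad\text{with the error in }\B,\qquad\|\tilde Vf_X\|_{-1}\le C\vs^2 .
\end{equation}
Duhamel's formula in $\B_{-1}$ and Lemma \ref{spec}(b) yield
\[
\|(1-\PP)f\|_{-1}\le C\|f(0)\|_\B e^{-\nu s}+o(\vs).
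\]
Since $|\PP f|\le\delta_0\vs$, we get $\|f\|_{-1}\le C\delta_0\vs+o(\vs)$.

By Lemma \ref{prod}(c), $|(\tilde Vf_X,f)_\B|\le C\vs\|f\|_\B^2$. A bounded sequence in $\B$ which tends to zero in $\B_{-1}$ tends weakly to zero. As $\mathcal K$ is compact, it follows that $\|\mathcal Kf\|_\B\le\frac1{100}\|f\|_\B+C\|f\|_{-1}$. Lemma \ref{spec}(a) now gives
\[
\frac d{ds}\|f\|_\B^2\le-\frac1{10}\|f\|_\B^2+C\|f\|_{-1}^2+o(\vs)^2 .
\]
Thus $\|f\|_\B\le C\delta_0\vs+o(\vs)$. Fix $\delta_0$ so that $C\delta_0\le\frac14$. Together with \eqref{om} and \eqref{ps}, this improves the second bound in \eqref{H}.

\emph{Step 5: transversality.} If $|\PP f|=\delta_0\vs$, then \eqref{feq} and Lemma \ref{spec}(b) give
\[
\frac d{ds}\frac{|\PP f|}{\vs}\ge(\nu-\nu_0)\delta_0-o(1)>0.
\]
If $|U_*|=\lambda^{1/4}$, then \eqref{cauchy} gives
\[
\frac d{ds}\frac{|U_*|}{\lambda^{1/4}}\ge\frac{1-\mu}4-C\lambda^{1/4}>0 .\qedhere
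\]
\end{proof}

\subsection{The original nonlinear MHD problem}
\begin{proof}[Proof of Theorem \ref{thm2}]
The parameter $\mathbf x=(\mathsf p/\delta_0\delta,\ \theta/\eps^{1/4})$ ranges over the ball $|\mathbf x|\le2$. By \eqref{start} and Propositions \ref{local} and \ref{boot}, the solution exists and satisfies \eqref{H} as long as $|\Xi|\le1$. Let $s_*(\mathbf x)$ be the first time at which $|\Xi|\ge1$.

Suppose that $s_*$ is finite for every $\mathbf x$. By continuous dependence and the transversality in Proposition \ref{boot}, $s_*$ is continuous, and so is the map $\mathbf x\mapsto\Xi(s_*(\mathbf x))$. On $|\mathbf x|=2$ we have $s_*=0$, and the map is within $\frac12$ of the identity by \eqref{start}. By Brouwer's theorem it has a zero. This contradicts $|\Xi(s_*)|\ge1$.

Hence for some $\mathbf x$ the solution is smooth on $[0,T)$ and satisfies \eqref{H} for all $s$. Undo the rotation and the Galilean transformations. By \eqref{data}, the datum has the asserted properties.

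The $L^\infty$ bound in (i) is in Proposition \ref{boot}. For the H\"older bound, note that $\lambda^{1/2}=\eps^{1/2+\gamma}r^\gamma$ and $\gamma<\frac12$. Take two points of one half-plane at distance $\varrho\le1$. If $\varrho\le r(t)$, apply Morrey's inequality at time $t$. Otherwise apply it at the earlier time when $r=\varrho$, and use \eqref{cauchy}. In both cases the values of $U(t)$ differ by at most $C\eps^{1/2}\varrho^\gamma$.

By \eqref{dlin} and \eqref{wave}, $r\eta_{xx}|_{y=0}\to\varkappa^{-1}H\bp$ in $\B$. The slope $q$ is small, and tends to zero locally uniformly in $X$. Since $H\bp$ vanishes at infinity and $\ell=(1-t/T)^{1/\mu}$, this proves (ii). Finally, (iii) is \eqref{om} in the original variables.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmc}]
Move the prescribed point to the origin. Rotate and boost so that the tangent there is horizontal and the normal speed vanishes. Let $\bar u,b$ be the horizontal components of the fields at that point. Define $y$ and $\chi$ by
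\[
\vh=b(\pd_2,-\pd_1)y,\qquad\vv=(\pd_2,-\pd_1)(\bar uy-\chi),
\]
with $y=0$ on the interface and $\chi$ continuous. The datum becomes a pair of gradients $U^\flat$ which vanishes at the origin, is a constant state outside a compact set, and satisfies $|U^\flat|\le C\eps_1$.

Keep $\bar u,b$ fixed, and dilate space and time by $\eps^{-4}$. In \eqref{data}, replace $\theta$ by $U^\flat(\eps^4\,\cdot)+\theta^\sharp$. Here $\theta^\sharp$ is the gradient of the piecewise linear potentials of $\theta$, cut off at radius $\eps^{-3}$. These two terms contribute $O(\eps^{3/4})$ to the rescaled $\nabla U$ in $\X$, and to its boundary components in $\B$. Their sum is $\theta+O(\eps^3)$ for $|Z|\le2/\eps$. So \eqref{start} still holds.

The only change in Proposition \ref{boot} is that $\eps^{1/4}$ becomes $\eps_1+\eps^{1/4}$ in the bound for $\|U\|_{L^\infty}$ and in \eqref{small}. With $\eps_1=\delta$ this is still $o(1)$, so the preceding proof applies. In the original scale the modification has size $O(\eps^{1/4})$ and is supported in a disc of radius $O(\eps)$, and the blow-up time is $\eps^3/\mu$.
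\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By \eqref{Syr}, the vectors $\vh^0_+$ and $\vh^0_-$ are linearly independent. The unit tangent vectors $\ve_1$ with
\[
|(\vv^0_+-\vv^0_-)\cdot\ve_1|<|\vh^0_+\cdot\ve_1|+|\vh^0_-\cdot\ve_1|
\]
form an open set. It is nonempty, since it contains those orthogonal to $\vv^0_+-\vv^0_-$. Choose $\ve_1$ in this set, orthogonal to none of $\vh^0_+$, $\vh^0_-$, $\vh^0_+\pm\vh^0_-$. Then $u^0_\pm=\vv^0_\pm\cdot\ve_1$ and $b^0_\pm=\vh^0_\pm\cdot\ve_1$ satisfy \eqref{hyp}.

Let $\ve_2$ be the normal and $\ve_3=\ve_1\times\ve_2$. Extend the solution of Theorem \ref{thm2} independently of $x_3$, with the constant third components $\vv^0_\pm\cdot\ve_3$ and $\vh^0_\pm\cdot\ve_3$. The result solves (MHD)--(BC) in $\R^3$. By (i), the strict inequality \eqref{Syr} holds uniformly when $\eps$ is small.
\end{proof}

\appendix
\section{Proof of Proposition \ref{local}}

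\begin{proof}
Let $\mathbb P$ be the orthogonal projection of $L^2(\R^2;\R^4)$ onto pairs of gradients, and put
\[
A_0=\begin{pmatrix}L_{PP}&0\\0&-L_{SS}\end{pmatrix},\qquad
A_1=\begin{pmatrix}L_{PS}+L_{SP}&L_{SS}\\L_{SS}&0\end{pmatrix}.
\]
These matrices are symmetric, and $A_0>0$ for small $U$ because $\bar a^+\bar a^-<0$. Since $S_t-P_x$ is a gradient, \eqref{sys} is equivalent to
\[
\mathbb PE=0,\qquad E=A_0U_t+A_1U_x,\qquad U-\theta\in\operatorname{ran}\mathbb P.
\]
Write $U'=(P_1,S_1)$ and $U''=(P_2,S_2)$, and split $E$ likewise. The constraints give
\begin{equation}\label{con}
\pd_yU'=\pd_xU'',\qquad\pd_yE''=-\pd_xE'.
\end{equation}

\emph{The linear problem.} Evaluate $A_0,A_1$ at a given small smooth $\tilde U$. Truncation of the $x$-frequencies commutes with $\mathbb P$, so Friedrichs' method gives a solution in $L^2_yH^\infty_x$. For each $y$, the definition of $E''$ is a symmetric hyperbolic $2\times2$ system for $U''$, with sources $E''$, $U'_t$ and $U'_x$. By \eqref{con}, a $y$-derivative of these sources costs two derivatives of $U$ in $(t,x)$. Induction on the number of $y$-derivatives shows that $U-\theta\in C^\infty_tH^\infty$.

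\emph{Iteration.} Let $\|w\|_k=\sum_{j+2l\le k}\|\pd_x^j\pd_y^lw\|_{L^2}$, so that $\|w\|_{L^\infty}\le C\|w\|_3$. Let $k\ge10$. For $l=0$, apply $\pd_x^j$ to $\mathbb PE=0$. For $l\ge1$, apply $\pd_x^j\pd_y^l$ to the $2\times2$ system and use \eqref{con}. In each commutator, one factor has weight at most $k/2$ and is bounded. Positivity of $A_0$ and interpolation give
\[
\|U_t\|_{k-1}\le C\|U-\theta\|_k,
\]
with $C$ depending on $\|\tilde U-\theta\|_k$. Symmetry then gives $\mathcal E_k'\le C\mathcal E_k$ for an energy $\mathcal E_k\simeq\|U-\theta\|_k^2$, with $C$ depending also on $\|\tilde U_t\|_{k-1}$.

So the iterates $\tilde U\mapsto U$ are bounded for $k=10$ on a time interval depending only on $\|U_0-\theta\|_{10}$, and they contract in $L^2$. For $k>10$ the estimates are linear in the highest norms, so all norms are bounded on the same interval. This proves existence. The $L^2$ estimate for differences and interpolation give uniqueness and continuous dependence.

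\emph{Continuation.} Suppose that $U$ is small and that $U_t,\nabla U$ are bounded. Moser's inequalities in $x$, applied for each $y$ to $\pd_x^j\mathbb PE=0$, give
\[
\|U_t\|_{L^2_yH^{k-1}_x}\le C\|U-\theta\|_{L^2_yH^k_x}
\]
and then a linear differential inequality for the energy in $L^2_yH^k_x$. So these norms stay bounded for all $k$.

By \eqref{con} and the formula for $\omega^\pm$ preceding \eqref{rec}, $U_y$ is a linear function of $(U_x,\omega^+,\omega^-)$ with coefficients smooth in $U$. Moser's inequalities and interpolation give
\[
\|U-\theta\|_{H^k}\le C\big(\|U-\theta\|_{L^2_yH^k_x}+\|(\omega^+,\omega^-)\|_{H^{k-1}}\big).
\]
Finally, \eqref{alf} gives $\frac d{dt}\|\omega^\pm\|_{H^{k-1}}\le C\|U-\theta\|_{H^k}$. By Gronwall's inequality all $H^k$ norms stay bounded, and the solution can be continued.
\end{proof}

\end{document}
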